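\documentclass[reqno,11pt]{amsart}
\usepackage[letterpaper,hmargin=1.25in,vmargin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb}
\usepackage[unicode,hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LE}{\mathrm{G}}
\newcommand{\vc}[1]{\mathbf{#1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lin}{span}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A sharp bound for lattice points]{A sharp bound for lattice points in terms of successive minima}
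\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $K\subset\R^n$ be a convex body, let $\Lambda$ be a full-rank lattice, and let $\lambda_1,\ldots,\lambda_n$ be the successive minima of $(K-K)/2$. We prove the discrete form
$$\#(K\cap\Lambda)\le\prod_{i=1}^n\left(\frac{2}{\lambda_i}+1\right)$$
of Minkowski's second theorem, and we show that only lattice boxes attain equality. The recent theorem of Wang and Xue gives the factors $2/\lambda_i+i$. Our bound is the one conjectured by Betke, Henk and Wills, except that its factors are not rounded down. It proves their conjecture whenever the numbers $2/\lambda_i$ are integers, and up to a factor $(4/3)^n$ in general. We also show that the discrete monotonicity property, introduced by Malikiosis as a route to the rounded bound, fails in every dimension $n\ge7$. The main proof applies the Brunn--Minkowski inequality to nonconvex sumsets along a flag of subspaces.
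\end{abstract}
\maketitle

\section{Introduction}\label{sec:1}

A convex body in $\R^n$ is a compact convex set with interior points. For a convex body $K$ and a full-rank lattice $\Lambda\subset\R^n$, write $\LE(K,\Lambda)=\#(K\cap\Lambda)$ and $K_s=\frac12(K-K)$. The successive minima that we consider are
$$\lambda_i=\lambda_i(K_s,\Lambda)=\min\{\rho>0:\dim(\rho K_s\cap\Lambda)\ge i\},\qquad 1\le i\le n.$$
Minkowski's second theorem states that
\begin{equation}\label{eq:mink}
\frac1{n!}\le\theta(K,\Lambda)\le1,\qquad\text{where}\quad
\theta(K,\Lambda)=\frac{\vol_n(K)}{\det\Lambda}\prod_{i=1}^n\frac{\lambda_i}{2}.
\end{equation}
In 1993, Betke, Henk and Wills \cite[Conjecture 2.1]{BHW} asked for a version of the upper bound that counts lattice points. They considered origin-symmetric bodies, and the general formulation is due to Malikiosis \cite{Mal}.

\begin{conjecture}[Betke--Henk--Wills]\label{conj}
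Every convex body $K\subset\R^n$ and every full-rank lattice $\Lambda$ satisfy
\begin{equation}\label{eq:conj}
\LE(K,\Lambda)\le\prod_{i=1}^n\left\lfloor\frac2{\lambda_i}+1\right\rfloor.
\end{equation}
\end{conjecture}

The conjecture is known for $n\le3$ \cite{BHW,Mal} and for ellipsoids \cite{MalE}. For general bodies, two kinds of weaker estimate have been obtained. The first allows a multiplicative loss. Henk \cite{Henk} proved \eqref{eq:conj} for symmetric bodies up to the factor $2^{n-1}$, and Malikiosis \cite{Mal} proved it for all bodies up to $\frac4e(\sqrt3)^{n-1}$. Let $\ell$ denote the number of indices with $\lambda_i\le2$. Tointon \cite{Toi} showed that
\begin{equation}\label{eq:toi}
\LE(K,\Lambda)\le\left(1+\frac{\mu_\ell}2\right)^{\ell}\prod_{i=1}^{\ell}\frac2{\mu_i}
\qquad\text{if }0<\mu_1\le\cdots\le\mu_\ell\text{ and }\mu_i\le\lambda_i,
\end{equation}
which reduces the loss to $(3/2)^n$.

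The second kind of estimate has the form $\prod_i(2/\lambda_i+c_i)$, with $c_i$ independent of $K$. Any such bound recovers the upper bound in \eqref{eq:mink} under dilation \cite{BHW}. Freyer and Lucas \cite{FL} obtained $c_i=n$. Wang and Xue \cite[Theorem 1.1]{WX} recently proved that
\begin{equation}\label{eq:wx}
\LE(K,\Lambda)\le\frac{\vol_n(K)}{\det\Lambda}\prod_{i=1}^n\left(1+\frac{i\lambda_i}2\right),
\end{equation}
and deduced $c_i=i$. The bound with $c_i=1$ has been studied through Ehrhart polynomials \cite{HSW,BHHL}. This approach gives it for special classes, such as lattice parallelepipeds and symmetric lattice-face polytopes.

We prove the bound with $c_i=1$ for all convex bodies and determine when it is attained.

\begin{theorem}\label{thm:main}
Let $K\subset\R^n$ be a convex body and let $\Lambda$ be a full-rank lattice. Then
\begin{equation}\label{eq:main}
\LE(K,\Lambda)\le\prod_{i=1}^n\left(\frac2{\lambda_i}+1\right).
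\end{equation}
The bodies attaining equality are exactly the lattice boxes
$$K=\vc z+\sum_{i=1}^n[\vc 0,m_i\vc b_i],$$
with $\vc z\in\Lambda$, positive integers $m_i$, and a basis $\vc b_1,\ldots,\vc b_n$ of $\Lambda$.
\end{theorem}

Because of the boxes, none of the additive constants in \eqref{eq:main} can be lowered. For Conjecture~\ref{conj} we obtain the following.

\begin{corollary}\label{cor:floor}
Let $\ell$ be the number of indices with $\lambda_i\le2$. Then
\begin{equation}\label{eq:short}
\LE(K,\Lambda)\le\prod_{i=1}^{\ell}\left(\frac2{\lambda_i}+1\right).
\end{equation}
In particular, Conjecture~\ref{conj} holds if $2/\lambda_1,\ldots,2/\lambda_\ell$ are integers. Without this assumption,
\begin{equation}\label{eq:43}
\LE(K,\Lambda)\le\left(\frac43\right)^{\ell}\prod_{i=1}^n\left\lfloor\frac2{\lambda_i}+1\right\rfloor.
\end{equation}
\end{corollary}

Inequality \eqref{eq:short} implies \eqref{eq:toi} for every choice of the $\mu_i$, since $(1+\mu_\ell/2)\,2/\mu_i\ge2/\mu_i+1$. To compare with \eqref{eq:wx}, rewrite \eqref{eq:main} as
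$$\LE(K,\Lambda)\le\frac1{\theta(K,\Lambda)}\cdot\frac{\vol_n(K)}{\det\Lambda}\prod_{i=1}^n\left(1+\frac{\lambda_i}2\right).$$
This is stronger than \eqref{eq:wx} exactly when $\theta(K,\Lambda)>\prod_i(2+\lambda_i)/(2+i\lambda_i)$. If $\lambda_1\ge1$, for instance, the threshold is at most $2\cdot3^n/(n+2)!$. Below the threshold \eqref{eq:wx} is the better bound, and it is attained by integral dilates of unimodular simplices, which have $\theta=1/n!$. The two bounds combine to a family of sharp inequalities. Choose linearly independent vectors $\vc v_i\in\lambda_iK_s\cap\Lambda$ and put $F_k=\lin\{\vc v_1,\ldots,\vc v_k\}$.

\begin{corollary}\label{cor:mixed}
Let $0\le k\le n$ and let $\pi$ be the orthogonal projection onto $F_k^\perp$. Then
$$\LE(K,\Lambda)\le\frac{\vol_{n-k}(\pi K)}{\det(\pi\Lambda)}
\prod_{i=1}^k\left(\frac2{\lambda_i}+1\right)\prod_{i=k+1}^n\left(1+\frac{(i-k)\lambda_i}2\right).$$
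For each $k$ there are bodies attaining equality.
\end{corollary}

Here zero-dimensional volumes and determinants equal one. The case $k=n$ is \eqref{eq:main}. The case $k=0$ is \eqref{eq:wx}, which we use in the proof of this corollary and nowhere else.

We do not settle Conjecture~\ref{conj} for nonintegral $2/\lambda_i$. Our last result shows that a known approach to the rounding cannot succeed. For a positive integer $r$, let $D_\Lambda(K,r)$ be the number of cosets of $r\Lambda$ in $\Lambda$ that meet $K$. The {\it discrete monotonicity property} of Malikiosis \cite[Definition 4.2.1]{Mal} requires that $D_\Lambda(K,r)/r^n$ be nonincreasing in $r$, together with the analogous statement for every subgroup of $\Lambda$. He proved that it implies \eqref{eq:conj}, and Xue \cite{Xue} established it for subgroups of rank at most two.

\begin{theorem}\label{thm:dmp}
For every $n\ge7$ there are an origin-symmetric parallelepiped $K\subset\R^n$ and a full-rank lattice $\Lambda$ such that
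$$\frac{D_\Lambda(K,2)}{2^n}<\frac{D_\Lambda(K,3)}{3^n}.$$
\end{theorem}

Two ingredients in the proof of Theorem~\ref{thm:main} are classical. One is to bound the size of a finite set $X\subseteq K$ through the inclusion $X+tK\subseteq(1+t)K$, as Danzer and Gr\"unbaum \cite{DG} did for antipodal sets. Tointon \cite{Toi} uses the same inclusion to prove \eqref{eq:toi}. The other is to compare unions of translates at the successive scales $t=\lambda_i/2$ by slicing along the subspaces $F_i$, as in Minkowski's own proof; see \cite{Henk}. The new step is the passage from one scale to the next. We apply the Brunn--Minkowski inequality to the nonconvex union of translates. The bound on $\#X$ already obtained in the current dimension then shows that the ratio $\vol(X+tL)/\vol((1+t)L)$, for a suitable convex body $L$, keeps its lower bound as $t$ grows.

In Sect.~\ref{sec:2} we restate the problem for finite sets in a normed space. Sect.~\ref{sec:3} contains the sumset inequality, and Sect.~\ref{sec:4} proves Theorem~\ref{thm:main} together with its equality cases. The two corollaries are derived in Sect.~\ref{sec:5}, and Theorem~\ref{thm:dmp} is proved in Sect.~\ref{sec:6}.

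\section{Reduction to separated sets}\label{sec:2}

Fix $K$, $\Lambda$, the vectors $\vc v_i$, and the flag $\{\vc 0\}=F_0\subset F_1\subset\cdots\subset F_n=\R^n$ from the introduction. Let $\|\cdot\|$ be the norm with unit ball $K-K$. All diameters refer to this norm. Volumes in subspaces and orthogonal complements refer to the Euclidean structure, and a point has $\vol_0$ equal to one. Put
$$t_i=\frac{\lambda_i}2,\qquad P_d=\prod_{i=1}^d\left(1+\frac1{t_i}\right),\qquad t_0=0,\quad P_0=1.$$
Thus $0<t_1\le\cdots\le t_n$ and $\|\vc v_i\|\le t_i$, and the right-hand side of \eqref{eq:main} is $P_n$.

\begin{definition}
A set is {\it small} if its diameter is at most one. A nonempty finite set $X$ is {\it separated} if, for $1\le i\le n$,
$$\|\vc x-\vc y\|\ge t_i\qquad\text{whenever }\vc x,\vc y\in X\text{ and }\vc x-\vc y\notin F_{i-1}.$$
\end{definition}

Both properties pass to translates and to nonempty subsets. The body $K$ is small by the choice of the norm.

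\begin{lemma}\label{lem:sep}
Every $\vc z\in\Lambda\setminus F_{i-1}$ satisfies $\|\vc z\|\ge t_i$. Hence $K\cap\Lambda$, if nonempty, is small and separated.
\end{lemma}

\begin{proof}
Let $j\le i$ be the least index with $t_j=t_i$. If $\|\vc z\|<t_i$, then $\vc v_1,\ldots,\vc v_{j-1},\vc z$ are $j$ independent lattice vectors of norm less than $t_j$. This contradicts the definition of $\lambda_j$.
\end{proof}

In the induction we meet subsets of $F_d$ that do not affinely span $F_d$. The next lemma deals with them.

\begin{lemma}\label{lem:hull}
Every small nonempty finite set $X\subset F_d$ lies in a small convex body of $F_d$.
\end{lemma}

\begin{proof}
Put $N=\#X$. The centroid of $X$ has distance at most $1-1/N$ from each point of $X$. Let $B$ be the ball in $F_d$ of radius $1/(2N)$ about the centroid. Then $X\cup B$ is small, and taking the convex hull does not change the diameter.
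\end{proof}

\section{The sumset inequality}\label{sec:3}

We use the general Brunn--Minkowski inequality; see \cite{HM} and \cite[Sect.~4]{Gar}. If $d\ge1$ and $A,B\subset\R^d$ are compact sets of positive volume, then
\begin{equation}\label{eq:bm}
\vol_d(A+B)^{1/d}\ge\vol_d(A)^{1/d}+\vol_d(B)^{1/d},
\end{equation}
and equality forces $A$ and $B$ to be homothetic convex bodies.

Given $k$, let $\pi$ be the orthogonal projection onto $F_k^\perp$. For a set $M$ and a point $\vc w\in F_k^\perp$, write
$$M_{\vc w}=(M-\vc w)\cap F_k$$
for the fiber of $M$ over $\vc w$, moved into $F_k$. If $X$ is small and separated, so is $X_{\vc c}$ for each $\vc c\in\pi X$. If $L$ is a small convex body of $F_d$ and $d>k$, then $L_{\vc w}$ is a small convex body of $F_k$ for each $\vc w$ in the relative interior of $\pi L$.

\begin{lemma}\label{lem:slice}
Let $0\le k<d\le n$ and suppose that $t_{k+1}=t_d$. Let $X\subset F_d$ be separated and let $L$ be a small convex body of $F_d$. Then
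\begin{equation}\label{eq:slice}
\vol_d(X+t_dL)=t_d^{\,d-k}\sum_{\vc c\in\pi X}\int_{\pi L}\vol_k(X_{\vc c}+t_dL_{\vc w})\,d\vc w.
\end{equation}
\end{lemma}

\begin{proof}
If $\vc x,\vc y\in X$ and $\pi\vc x\ne\pi\vc y$, then $\|\vc x-\vc y\|\ge t_{k+1}=t_d$. Two interior points of $L$ are at distance less than one, so $\vc x+t_dL$ and $\vc y+t_dL$ have disjoint interiors in $F_d$. Hence the volume of $X+t_dL$ is the sum of the volumes of the sets $\vc c+X_{\vc c}+t_dL$, for $\vc c\in\pi X$. The fiber of such a set over $\vc c+t_d\vc w$ is $X_{\vc c}+t_dL_{\vc w}$. Fubini's theorem now gives \eqref{eq:slice}.
\end{proof}

The following two statements are proved together, since each is needed for the other.

\begin{proposition}\label{prop:sum}
Let $0\le d\le n$ and let $X\subset F_d$ be small and separated. Then
\begin{equation}\label{eq:card}
\#X\le P_d.
\end{equation}
Moreover, for every small convex body $L$ of $F_d$ and every $t\ge t_d$,
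\begin{equation}\label{eq:sum}
\vol_d(X+tL)\ge\frac{\#X}{P_d}\,(1+t)^d\vol_d(L).
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $d$. For $d=0$ the sets $X$ and $L$ are single points, and both statements are equalities. Let $d\ge1$.

We first prove \eqref{eq:sum} for $t=t_d$. Apply Lemma~\ref{lem:slice} with $k=d-1$. Since $t_d\ge t_{d-1}$, the induction hypothesis \eqref{eq:sum} applies to the integrand for almost every $\vc w$. Therefore
\begin{equation}\label{eq:start}
\begin{aligned}
\vol_d(X+t_dL)&\ge t_d\sum_{\vc c\in\pi X}\frac{\#X_{\vc c}}{P_{d-1}}(1+t_d)^{d-1}\int_{\pi L}\vol_{d-1}(L_{\vc w})\,d\vc w\\
&=\frac{\#X}{P_{d-1}}\,t_d(1+t_d)^{d-1}\vol_d(L)
=\frac{\#X}{P_d}\,(1+t_d)^d\vol_d(L).
\end{aligned}
\end{equation}

Next, use Lemma~\ref{lem:hull} to choose a small convex body $L'$ of $F_d$ containing $X$. By convexity, $X+t_dL'\subseteq(1+t_d)L'$. Comparing volumes and applying \eqref{eq:start} to $L'$ gives \eqref{eq:card}.

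Finally, let $L$ be any small convex body of $F_d$ and let $t>t_d$. Put $\rho=(\#X/P_d)^{1/d}$. We have just shown that $\rho\le1$. Since $L$ is convex, $X+tL=(X+t_dL)+(t-t_d)L$. By \eqref{eq:bm} and \eqref{eq:start},
\begin{equation}\label{eq:chain}
\begin{aligned}
\vol_d(X+tL)^{1/d}&\ge\vol_d(X+t_dL)^{1/d}+(t-t_d)\vol_d(L)^{1/d}\\
&\ge\bigl(\rho(1+t_d)+(t-t_d)\bigr)\vol_d(L)^{1/d}\\
&\ge\rho(1+t)\vol_d(L)^{1/d}.
\end{aligned}
\end{equation}
This is \eqref{eq:sum}.
\end{proof}

\begin{remark}
The lattice plays no role in Proposition~\ref{prop:sum}. The statement holds for any norm, any complete flag, and any numbers $0<t_1\le\cdots\le t_n$.
\end{remark}

For the equality cases we record when \eqref{eq:chain} is tight.

\begin{lemma}\label{lem:tight}
If equality holds in \eqref{eq:sum} for some $t>t_d$, then $\#X=P_d$ and $\conv X$ is a translate of $L$.
\end{lemma}

\begin{proof}
This is trivial for $d=0$. For $d\ge1$, all three inequalities in \eqref{eq:chain} are equalities. The third gives $\rho=1$. The first shows that $X+t_dL$ is a convex body homothetic to $L$, and the second shows that the ratio is $1+t_d$. Taking convex hulls, we find $\conv X+t_dL=\vc z+L+t_dL$ for some $\vc z$. Comparing support functions gives $\conv X=\vc z+L$.
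\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:4}

\subsection{The upper bound}
We may assume that $K\cap\Lambda\ne\varnothing$. This set is small and separated by Lemma~\ref{lem:sep}. Hence \eqref{eq:card} with $d=n$ gives $\LE(K,\Lambda)\le P_n$, which is \eqref{eq:main}. \qed

\subsection{The equality cases}
For positive integers $m_1,\ldots,m_d$, a {\it grid of type $(m_1,\ldots,m_d)$} is a set
$$\{\vc z+j_1\vc b_1+\cdots+j_d\vc b_d:\ j_i\in\{0,1,\ldots,m_i\}\}$$
with linearly independent $\vc b_1,\ldots,\vc b_d$. For $d=0$ this is a single point. We treat one block of equal successive minima at a time. Each block leads to a tiling of a convex body by homothetic copies of itself. The description of such tilings goes back to Groemer \cite{Gro}, and we include a proof of the form that we need.

\begin{lemma}\label{lem:tile}
Let $m\ge1$ and $t>0$. Let $C\subset\R^m$ be a convex body and let $Y\subseteq C$ be a finite set with
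$$Y+tC=(1+t)C,\qquad \#Y=(1+1/t)^m.$$
Then $1/t$ is an integer and $Y$ is a grid of type $(1/t,\ldots,1/t)$.
\end{lemma}

\begin{proof}
The assumptions are preserved when one affine bijection is applied to both $C$ and $Y$. A comparison of volumes shows that the tiles $\vc y+tC$, $\vc y\in Y$, have disjoint interiors. If $\vc p$ is an extreme point of $C$, then $(1+t)\vc p=\vc y+t\vc x$ with $\vc y\in Y$ and $\vc x\in C$ forces $\vc p=\vc y$. Hence $C$ is a polytope.

We show that $C$ is a parallelepiped, and may assume $m\ge2$. Let $H$ be a facet. Choose affine coordinates with $C\subseteq\{x_m\ge0\}$ and $H\subset\{x_m=0\}$, and put $f(s)=\vol_{m-1}(C\cap\{x_m=s\})$. For small $s>0$, the hyperplane $x_m=ts$ meets only the tiles with $\vc y\in H$, and it passes through their interiors. Thus
$$(1+t)^{m-1}f\left(\frac{ts}{1+t}\right)=\#(Y\cap H)\,t^{m-1}f(s).$$
Since $f(s)\to f(0)>0$ as $s\downarrow0$, the two constant factors agree. So $f(ts/(1+t))=f(s)$, and iteration gives $f(s)=f(0)$ for all small $s>0$. The section at height $s/2$ contains the Minkowski average of the sections at heights $0$ and $s$. By the equality case of \eqref{eq:bm}, the section at height $s$ is a translate of $H$. Hence $C\cap\{x_m\le s\}$ is a prism over $H$ for small $s$. Consequently, each vertex of $H$ lies on exactly one edge not contained in $H$, and all these edges are parallel.

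Let $\vc p$ be a vertex of $C$. Each edge at $\vc p$ lies outside some facet through $\vc p$, and this facet contains all other edges at $\vc p$. The edge directions at $\vc p$ are therefore linearly independent; call them $\vc u_1,\ldots,\vc u_m$. Let $\vc p'$ be the neighbor of $\vc p$ in direction $\vc u_j$. For $i\ne j$, the vertex $\vc p'$ lies in the facet through $\vc p$ that omits $\vc u_i$, so it has an edge parallel to $\vc u_i$. Thus adjacent vertices have the same $m$ edge directions up to sign. The edge graph is connected, so every facet is parallel to the span of $m-1$ of the $\vc u_i$. Hence $C$ is a parallelepiped.

We may now take $C=[0,1]^m$. The tiles meeting the first coordinate axis are those with $\vc y$ on that axis. They divide an interval of length $1+t$ into intervals of length $t$, so $1/t$ is an integer. The grid $Y_0=\{0,t,2t,\ldots,1\}^m$ also gives a tiling of $(1+t)C$. Therefore the counting measures of $Y$ and $Y_0$ have the same convolution with the indicator function of $tC$, almost everywhere. The Fourier transform of this indicator function is nonzero almost everywhere, so $Y=Y_0$.
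\end{proof}

Call a nonempty finite set $X$ {\it lattice-convex} if $X=\conv X\cap(\vc x+\Lambda)$ for $\vc x\in X$. This property passes to the fibers $X_{\vc c}$.

\begin{lemma}\label{lem:grid}
Let $X\subset F_d$ be small, separated and lattice-convex, with $\#X=P_d$. Then $1/t_1,\ldots,1/t_d$ are integers and $X$ is a grid of type $(1/t_1,\ldots,1/t_d)$. Moreover, every small convex body $L$ of $F_d$ that contains $X$ equals $\conv X$.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Let $d\ge1$, put $t=t_d$, and let $L\supseteq X$ be a small convex body of $F_d$. One exists by Lemma~\ref{lem:hull}. By \eqref{eq:sum}, the closed subset $X+tL$ of $(1+t)L$ has full volume. Hence
\begin{equation}\label{eq:cover}
X+tL=(1+t)L.
\end{equation}
As in Lemma~\ref{lem:tile}, the extreme points of $L$ belong to $X$, so $L=\conv X$.

Let $k$ be the number of indices $i\ge1$ with $t_i<t$. Then $k<d$, $t_k<t=t_{k+1}$, and $P_d=P_k(1+1/t)^{d-k}$. By \eqref{eq:cover}, Lemma~\ref{lem:slice}, and \eqref{eq:sum} in $F_k$,
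\begin{align*}
(1+t)^d\vol_d(L)&=t^{d-k}\sum_{\vc c\in\pi X}\int_{\pi L}\vol_k(X_{\vc c}+tL_{\vc w})\,d\vc w\\
&\ge t^{d-k}(1+t)^k\frac{P_d}{P_k}\vol_d(L)=(1+t)^d\vol_d(L).
\end{align*}
So there is a set $\Omega$ of full measure in the relative interior of $\pi L$ such that $X_{\vc c}$ and $L_{\vc w}$ give equality in \eqref{eq:sum} for all $\vc c\in\pi X$ and $\vc w\in\Omega$. By Lemma~\ref{lem:tight}, we have $\#X_{\vc c}=P_k$ for all $\vc c\in\pi X$. The same lemma shows that all the sets $\conv X_{\vc c}$ and $L_{\vc w}$, $\vc w\in\Omega$, are translates of one convex body $Q$ of $F_k$. Write $L_{\vc w}=Q+\sigma(\vc w)$ for $\vc w\in\Omega$.

We claim that $\sigma$ extends to an affine map and that
\begin{equation}\label{eq:prism}
L_{\vc w}=Q+\sigma(\vc w)\qquad\text{for all }\vc w\in\pi L.
\end{equation}
For $\vc u\in F_k$, let $h_{\vc u}(\vc w)$ be the support function of $L_{\vc w}$ evaluated at $\vc u$. It is concave in $\vc w$, hence continuous on the relative interior of $\pi L$. The sum $h_{\vc u}+h_{-\vc u}$ is constant on $\Omega$, and therefore on the relative interior. So $h_{\vc u}$ is affine there. On $\Omega$ it differs from $\langle\sigma(\vc w),\vc u\rangle$ by a constant. Letting $\vc u$ run through a basis of $F_k$ gives the affine extension of $\sigma$. Continuity of the functions $h_{\vc u}$ then gives \eqref{eq:prism} on the relative interior. Since $L$ is the closure of its part over the relative interior of $\pi L$, the claim follows.

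For $\vc c\in\pi X$, the sets $\conv X_{\vc c}\subseteq L_{\vc c}$ are both translates of $Q$, so they coincide. Let $\vc c,\vc c'\in\pi X$. Translation by $\vc c'+\sigma(\vc c')-\vc c-\sigma(\vc c)$ maps the polytope $\vc c+L_{\vc c}$ onto $\vc c'+L_{\vc c'}$. The vertices of both polytopes lie in $X$, so this vector belongs to $\Lambda$. By lattice-convexity, the translation maps $\vc c+X_{\vc c}$ onto $\vc c'+X_{\vc c'}$. Thus $Z=X_{\vc c}-\sigma(\vc c)$ does not depend on $\vc c$, and
\begin{equation}\label{eq:product}
X=Z+\{\vc c+\sigma(\vc c):\vc c\in\pi X\}.
\end{equation}
By the induction hypothesis, $1/t_1,\ldots,1/t_k$ are integers and $Z\subset F_k$ is a grid of type $(1/t_1,\ldots,1/t_k)$. Furthermore, $\#\pi X=P_d/P_k=(1+1/t)^{d-k}$, and projecting \eqref{eq:cover} gives $\pi X+t\pi L=(1+t)\pi L$. By Lemma~\ref{lem:tile}, the number $1/t$ is an integer and $\pi X$ is a grid of type $(1/t,\ldots,1/t)$. As $\sigma$ is affine with values in $F_k$, formula \eqref{eq:product} shows that $X$ is a grid of the required type.
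\end{proof}

\begin{proof}[Equality in Theorem~\ref{thm:main}]
Suppose that $\LE(K,\Lambda)=P_n$. Apply Lemma~\ref{lem:grid} to $X=K\cap\Lambda$ and $L=K$. Then $X$ is a grid of type $(m_1,\ldots,m_n)$ with $m_i=1/t_i$, and
$$K=\conv X=\vc z+\sum_{i=1}^n[\vc 0,m_i\vc b_i].$$
Since $\vc z$ and $\vc z+\vc b_i$ lie in $X$, we have $\vc z,\vc b_i\in\Lambda$. The half-open cell $\vc z+\sum_i[0,1)\vc b_i$ is contained in $K$, so its only lattice point is $\vc z$. Hence $\vc b_1,\ldots,\vc b_n$ form a basis of $\Lambda$.

Conversely, a lattice box with $m_1\ge\cdots\ge m_n$ has $\lambda_i=2/m_i$ and contains $\prod_i(m_i+1)$ lattice points.
\end{proof}

\section{Rounding and projections}\label{sec:5}

To prove \eqref{eq:43} we take a weighted geometric mean of \eqref{eq:short} and the sublattice bound of Henk \cite{Henk}, whose short proof we repeat.

\begin{proof}[Proof of Corollary~\ref{cor:floor}]
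We may assume that $X=K\cap\Lambda$ is nonempty. If $\ell<n$, then $t_{\ell+1}>1$. Since $X$ is small and separated, all its differences lie in $F_\ell$. Thus a translate of $X$ lies in $F_\ell$, and \eqref{eq:card} gives \eqref{eq:short}. Put $q_i=\lfloor2/\lambda_i+1\rfloor$. Then $q_i\ge2$ for $i\le\ell$ and $q_i=1$ for $i>\ell$. In the integral case, \eqref{eq:short} is therefore \eqref{eq:conj}.

Let $m_i$ be the least of the numbers $1,2,4,\ldots$ that is at least $q_i$. Then $m_{i+1}$ divides $m_i$, and $m_it_i>1$. Also $m_i\le2q_i-2$ for $i\le\ell$ and $m_i=1$ for $i>\ell$. Choose a basis $\vc u_1,\ldots,\vc u_n$ of $\Lambda$ with $F_i=\lin\{\vc u_1,\ldots,\vc u_i\}$ for all $i$, and let $\Gamma$ be the lattice with basis $m_1\vc u_1,\ldots,m_n\vc u_n$. If $\vc z\in\Gamma\cap(F_i\setminus F_{i-1})$, then $\vc z/m_i\in\Lambda\setminus F_{i-1}$. Lemma~\ref{lem:sep} gives $\|\vc z\|\ge m_it_i>1$. So the points of $X$ are distinct modulo $\Gamma$, and
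$$\#X\le\prod_{i=1}^nm_i\le\prod_{i=1}^\ell(2q_i-2).$$
By \eqref{eq:short}, we also have $\#X\le\prod_{i\le\ell}(q_i+1)$. The arithmetic-geometric mean inequality now yields
$$(\#X)^3\le\prod_{i=1}^\ell(q_i+1)^2(2q_i-2)\le\prod_{i=1}^\ell\left(\frac{4q_i}3\right)^3.$$
This proves \eqref{eq:43}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mixed}]
The subspace $F_k$ is spanned by lattice vectors, so $\pi\Lambda$ is a full-rank lattice in $F_k^\perp$. By \eqref{eq:card}, every fiber of $K\cap\Lambda$ has at most $P_k$ points. Hence $\LE(K,\Lambda)\le P_k\,\LE(\pi K,\pi\Lambda)$. The vectors $\pi\vc v_{k+1},\ldots,\pi\vc v_n$ are independent, so $\lambda_j((\pi K)_s,\pi\Lambda)\le\lambda_{k+j}$ for $1\le j\le n-k$. Applying \eqref{eq:wx} to $\pi K$ and $\pi\Lambda$ gives the inequality.

For equality, take $\Lambda=\Z^n$, integers $m_1\ge\cdots\ge m_k\ge m\ge1$, and
$$K=[0,m_1]\times\cdots\times[0,m_k]\times m\Delta_{n-k},$$
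where $\Delta_{n-k}$ is the standard simplex. We may choose $\vc v_i=\vc e_i$, the standard basis vectors. Then $\lambda_i=2/m_i$ for $i\le k$ and $\lambda_i=2/m$ for $i>k$, and both sides equal $\binom{m+n-k}{n-k}\prod_{i\le k}(m_i+1)$.
\end{proof}

\section{The failure of discrete monotonicity}\label{sec:6}

We tilt the facets of the cube $[-2,2]^n$ by a skew-symmetric matrix. The resulting body misses one class modulo $2$, but at most $2n$ classes modulo $3$.

\begin{proof}[Proof of Theorem~\ref{thm:dmp}]
Let $\Lambda$ consist of the vectors in $\Z^n$ with even coordinate sum. Let $A$ be the skew-symmetric $n\times n$ matrix with $A_{ij}=2^j$ for $i<j$, and put
$$\varepsilon=\frac1{n2^{n+2}},\qquad T=I-\varepsilon A,\qquad U=\{\vc x\in\R^n:\|T\vc x\|_\infty<2\}.$$
Skew-symmetry gives $\langle T\vc x,\vc x\rangle=\sum_ix_i^2$. So $T$ is invertible and $U$ is an open origin-symmetric parallelepiped. Let $K=s\overline U$, where $s<1$ is so close to $1$ that $K\cap\Lambda=U\cap\Lambda$. Note that
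\begin{equation}\label{eq:error}
\varepsilon\|A\vc x\|_\infty\le\tfrac12\qquad\text{whenever }\|\vc x\|_\infty\le2.
\end{equation}

We first count classes modulo $2\Lambda$. Every nonzero $\vc p\in\Z^n$ satisfies
$$\|T\vc p\|_\infty\sum_i|p_i|\ge\langle T\vc p,\vc p\rangle=\sum_ip_i^2\ge\sum_i|p_i|,$$
so $2\vc p\notin U$. We have $2\vc e_1\in\Lambda$, and the class $2\vc e_1+2\Lambda$ consists of the vectors $2\vc p$ for which $\vc p\in\Z^n$ has odd coordinate sum. This class misses $U$, and hence $D_\Lambda(K,2)\le2^n-1$.

Since $\Lambda\cap3\Z^n=3\Lambda$, the number $D_\Lambda(K,3)$ counts the vectors $\vc p\in\{-1,0,1\}^n$ that are congruent modulo $3\Z^n$ to a point of $U\cap\Lambda$. If $\vc p$ has an even number of nonzero entries, then $\vc p$ itself lies in $U\cap\Lambda$ by \eqref{eq:error}.

Suppose that the number of nonzero entries is odd and at least three. If $h$ is the first index with $p_h\ne0$, then $(A\vc p)_h=\sum_{j>h}2^jp_j$ is a nonempty signed sum of distinct powers of two, so it is nonzero. As $\sum_ip_i(A\vc p)_i=0$, there is an index $i$ with $p_i(A\vc p)_i<0$. Put $\vc x=\vc p-3p_i\vc e_i$. Then $\vc x\in\Lambda$ and $x_i=-2p_i$. Since $A_{ii}=0$, we have $(A\vc x)_i=(A\vc p)_i$, and therefore
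$$(T\vc x)_i=-p_i\bigl(2+\varepsilon p_i(A\vc p)_i\bigr).$$
By the choice of $i$ and \eqref{eq:error}, this has absolute value less than $2$. Every other coordinate of $T\vc x$ has absolute value at most $3/2$. Thus $\vc x\in U\cap\Lambda$.

Only the $2n$ vectors $\pm\vc e_i$ remain, so $D_\Lambda(K,3)\ge3^n-2n$. For $n\ge7$ we have $(3/2)^n>2n$, and hence
$$\frac{D_\Lambda(K,3)}{3^n}\ge1-\frac{2n}{3^n}>1-\frac1{2^n}\ge\frac{D_\Lambda(K,2)}{2^n}.$$
\end{proof}

\begin{remark}
Theorem~\ref{thm:dmp} refutes a sufficient condition for Conjecture~\ref{conj}. It does not give a counterexample to the conjecture itself, which remains open for $n\ge4$.
\end{remark}

\end{document}
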